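\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\PP}{\mathcal P}
\newcommand{\T}{\mathsf T}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}[section]
\newtheorem{Example}{Example}
\newtheorem{Assumption}{A}

\begin{document}

\title{The Fatou theorem for fully nonlinear elliptic equations: a sharp criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We determine the uniformly elliptic operators $F$ for which every bounded viscosity solution of $F(D^2u)=0$ in a half-space has nontangential limits almost everywhere. This happens exactly when rapidly oscillating periodic solutions satisfy, asymptotically, one of the two mean value inequalities. Otherwise the generic bounded solution has limits almost nowhere. We also give explicit conditions, valid in Lipschitz domains. The Fatou theorem holds if the equation implies a linear inequality up to an error that is square-Dini at infinity, and this rate is optimal. It fails whenever the recession function of $F$ is odd and its equation is not linear. In particular, among odd homogeneous equations, the Fatou theorem characterizes the linear ones.
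\end{abstract}

\section{Introduction}

This paper concerns the boundary behavior of bounded viscosity solutions of the uniformly elliptic equation
\begin{equation}\label{eq}
F(D^2u)=0 .
\end{equation}
We ask for which operators such solutions have nontangential limits almost everywhere with respect to surface measure. In the half-space we give a necessary and sufficient condition, without assuming that $F$ is convex, homogeneous or smooth.

For harmonic functions the existence of such limits is Fatou's theorem. Carleson \cite{Car} proved a local version under a one-sided bound, and the works of Hunt and Wheeden \cite{HW} and Dahlberg \cite{D1} extend the theorem to Lipschitz domains. For linear equations with variable coefficients, limits exist almost everywhere with respect to elliptic measure, which may be singular \cite{CFK}. Square-Dini and Carleson conditions on the coefficients restore absolute continuity; see \cite{FJK} and, for nondivergence equations, \cite{Rios}.

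Nonlinear equations behave differently, even when they are translation invariant. Wolff \cite{W} constructed, for $p>2$, a bounded $p$-harmonic function in the half-plane with vertical limits almost nowhere. His starting point is a periodic solution whose limit at infinity differs from its mean on the boundary. Lewis \cite{Lew} treated $1<p<2$, and Akman, Lewis and Vogel \cite{ALV} covered further equations of $p$-Laplace type. In the positive direction, Manfredi and Weitsman \cite{MW} and Fabes, Garofalo, Mar\'in-Malave and Salsa \cite{FGMS} showed that limits exist on a set of positive Hausdorff dimension. The latter paper includes fully nonlinear equations.

These results leave open whether that set has full measure for \eqref{eq}. One case is classical in substance. If $F$ is convex, solutions are supersolutions of a linear equation with constant coefficients, and one can appeal to Littlewood's theorem \cite{Lit,D2}. Apart from equations that imply an exact linear inequality, we know of no published result that decides the question for \eqref{eq}.

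We show that Wolff's mechanism, acting in both directions at arbitrarily small scales, is the only obstruction. Write $d=n+1\ge2$ and $H=\{(x,t):x\in\R^n,\ t>0\}$. For a bounded continuous $g$ on $\R^n$, let $u_g$ be the bounded solution of \eqref{eq} in $H$ with boundary values $g$. We say that $g$ has period $\ell$ if it is $\ell\mathbb Z^n$-periodic. In that case $g$ has a mean $\langle g\rangle$, and $u_g$ tends to a constant $\T(g)$ as $t\to\infty$. The constant $\T(g)$ is the boundary layer tail studied in homogenization \cite{BM,Fel}. Define the two \emph{defects}
\begin{equation}\label{defects}
\beta^\pm(F):=\lim_{\ell\to0}\ \sup\Big\{\pm\big(\T(g)-\langle g\rangle\big)\ :\ g\in C(\R^n;[0,1])\text{ has a period}\le\ell\Big\}.
\end{equation}
Both are nonnegative, since $g$ may be constant. Our main result reads as follows.

\begin{Theorem}[Fatou criterion]\label{main}
Let $F$ be uniformly elliptic, with $F(0)=0$.
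\begin{enumerate}
\item If $\beta^+(F)=0$ or $\beta^-(F)=0$, every bounded solution of \eqref{eq} in $H$ has a nontangential limit at almost every point of $\partial H$.
\item If $\beta^+(F)>0$ and $\beta^-(F)>0$, there is a solution $0\le u\le1$ in $H$ such that
\[
\liminf_{t\to0}u(x,t)=0,\qquad \limsup_{t\to0}u(x,t)=1\qquad\text{for a.e. }x\in\R^n .
\]
Such solutions are residual among all solutions with values in $[0,1]$, for the topology of locally uniform convergence.
\end{enumerate}
\end{Theorem}

Data of unit size and small period produce large hessians, so the criterion tests $F$ at infinity. This allows us to decide between the two alternatives for broad classes of operators.

The paper proceeds as follows. Section \ref{setup} fixes the assumptions and outlines the proof, and Section \ref{examples} lists examples. Section \ref{tools} collects boundary estimates. In Section \ref{amplify} we show that a positive defect can be amplified, and in Section \ref{proofmain} we prove Theorem \ref{main}. Section \ref{dini} proves the Fatou theorem in Lipschitz domains under a one-sided square-Dini condition at infinity, and Section \ref{sharp} shows that this condition is optimal. In Section \ref{odd} we prove that, for homogeneous operators, both defects vanish only if the equation is linear. We deduce that the Fatou theorem fails in every bounded Lipschitz domain when $F$ is odd and nonlinear at infinity.

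\section{Assumptions and outline of the proof}\label{setup}

Let $\mathcal S(d)$ be the space of symmetric $d\times d$ matrices, with the Frobenius norm $|M|$. Let $\PP^\pm$ be the Pucci operators with constants $0<\lambda\le\Lambda$. The following is assumed throughout.

\begin{Assumption}\label{A1}
$F(0)=0$, and $\PP^-(M-N)\le F(M)-F(N)\le\PP^+(M-N)$ for all $M,N\in\mathcal S(d)$.
\end{Assumption}

Equations and inequalities are understood in the viscosity sense \cite{CC}. We often use two symmetries. If $u$ solves \eqref{eq}, so does
\begin{equation}\label{scaling}
X\mapsto c+a\,u(X/\sqrt a),\qquad a>0,\ c\in\R .
\end{equation}
Moreover, $1-u$ solves the equation of the \emph{dual operator} $\widetilde F(M):=-F(-M)$. Hence $\beta^\pm(\widetilde F)=\beta^\mp(F)$.

\begin{Definition}[cf.\ \cite{ST,PT}]
Put $F_\mu(M):=\mu F(M/\mu)$. If $F_\mu$ converges as $\mu\to0$, its limit $F^*$ is the recession function of $F$.
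\end{Definition}

The convergence is then locally uniform, and $F^*$ is positively homogeneous of degree one and satisfies A\ref{A1}. Theorem \ref{main} does not require $F^*$ to exist.

A \emph{graph domain} is a set $\Omega=\{(x,s):s>f(x)\}$, where $f$ has Lipschitz constant at most $L$. We write $[x,t]:=(x,f(x)+t)$ and identify $\partial\Omega$ with $\R^n$. Balls in $\R^d$ are denoted by $B_r$, and balls in $\R^n$ by $B'_r$. Set
\[
\Gamma_N(x):=\{[y,t]:|y-x|<Nt\},\qquad \Gamma_N^h(x):=\{[y,t]\in\Gamma_N(x):t<h\}.
\]
A nontangential limit at $x$ is a limit within every $\Gamma_N(x)$. We keep the notation $u_g$ for the bounded solution in $\Omega$ with boundary values $g$.

\begin{Definition}\label{defP}
The pair $(F,\Omega)$ has property {\rm(P)} if there is $\delta\in(0,1)$ such that
\[
r^2\le\delta b\quad\text{and}\quad\int_{B'_r(x_0)}(b-g)\,dx\le\delta b\,|B_r'|\qquad\Longrightarrow\qquad u_g[x_0,r]\ge\delta b
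\]
for all $b,r>0$, $x_0\in\R^n$ and $g\in C(\R^n;[0,b])$.
\end{Definition}

\subsection{Outline of the proof}

There is no representation formula for \eqref{eq}, so we rely on comparison. Property (P) says that a nonnegative solution cannot ignore a boundary set of nearly full measure. Suppose that a solution oscillates near every point of a set of positive measure. Take an interior point at which it is close to its lower limit. Nearly every vertical line below that point passes near a place where the solution is close to its upper limit. A sawtooth construction, in the tradition of \cite{Car}, shows that this contradicts (P).

\begin{Proposition}\label{local}
Assume that $(F,\Omega)$ has property {\rm(P)}. Let $u$ solve \eqref{eq} in $\Omega\cap U$, where $U$ is open. At almost every $x\in\partial\Omega\cap U$ such that $u$ is bounded below in some $\Gamma_1^h(x)$, the function $u$ has a finite nontangential limit.
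\end{Proposition}

In the half-space, $\beta^-(F)=0$ implies (P). On the other hand, a positive defect, however small, can be amplified to the largest possible discrepancy.

\begin{Proposition}\label{amp}
If $\beta^+(F)>0$, there are $v_j\in C(\R^n;[0,1])$ such that $v_j\to0$ in $L^1_{\rm loc}(\R^n)$ and $u_{v_j}\to1$ locally uniformly in $H$.
\end{Proposition}

The idea of iterating a periodic discrepancy is Wolff's \cite{W}. We replace his gap series by an extremal argument, which needs no homogeneity. When both defects are positive, Proposition \ref{amp} lets us push any boundary datum toward $0$ or toward $1$ with almost no effect in the interior. Baire's theorem then gives the second alternative.

\begin{Remark}
The equivalence in Theorem \ref{main} is proved for the half-space. In general Lipschitz domains we prove sufficient conditions for each alternative (Theorems \ref{thdini} and \ref{thodd}), and we do not claim a complete criterion there.
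\end{Remark}

\section{Examples}\label{examples}

The following statements are consequences of Theorems \ref{thdini}, \ref{thsharp} and \ref{thodd}.

\begin{Example}
Suppose that $F^*$ exists, and that $\tr(AM)<0$ on $\{F^*=0\}\setminus\{0\}$ for some positive definite $A$. This holds if $F^*=\PP^+$ and $\lambda<\Lambda$. Then $\tr(AM)\le0$ at all large zeros of $F$. The Fatou theorem therefore holds in Lipschitz domains, however slowly $F_\mu$ converges.
\end{Example}

\begin{Example}
Suppose that $F^*$ is convex or concave, and
\[
|F(M)-F^*(M)|\le C|M|\,\big(\log(2+|M|)\big)^{-\gamma}.
\]
Using a supporting hyperplane of $F^*$ at the origin, we see that the Fatou theorem holds if $\gamma>1/2$. It can fail for $\gamma=1/2$, even when $F^*$ is the laplacian.
\end{Example}

\begin{Example}
Let $A_1,A_2,A_3$ be positive definite and linearly independent. The median
\[
F(M)=\max_{i\ne j}\ \min\{\tr(A_iM),\tr(A_jM)\}
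\]
is an odd, homogeneous Isaacs operator. In every bounded Lipschitz domain it has a bounded solution with nontangential limits almost nowhere. The same holds in $\R^3$ for $\Delta u+\varepsilon\lambda_2(D^2u)=0$, where $\lambda_2$ is the middle eigenvalue and $\varepsilon>0$ is arbitrary.
\end{Example}

\section{Some boundary estimates}\label{tools}

We use the following facts from \cite[Chapters 2, 4 and 5]{CC}. If $u$ is a subsolution and $v$ a supersolution of \eqref{eq}, then $\PP^+(D^2(u-v))\ge0$. Functions in the Pucci class, defined by $\PP^-(D^2w)\le0\le\PP^+(D^2w)$, satisfy the interior H\"older estimate and, when nonnegative, the Harnack inequality. Solutions are stable under locally uniform convergence of functions and operators.

We also need Miller's barrier \cite{Mil}. There is a positive $C^2$ function on $\{(x,t):t\ge-L|x|\}\setminus\{0\}$, homogeneous of positive degree, which is a supersolution for $\PP^+$. Take a multiple of a small power of it. By Euler's identity, we obtain a positive function $\Psi$ on the same set, homogeneous of degree $\alpha\in(0,1)$, such that
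\begin{equation}\label{miller}
\PP^+(D^2\Psi)\le-|X|^{\alpha-2}.
\end{equation}

\begin{Lemma}\label{bdry}
Let $\Omega$ be a graph domain and $Z\in\partial\Omega$. Suppose that $\PP^+(D^2w)\ge0$ and $w\le1$ in $\Omega\cap B_R(Z)$, and that $\limsup w\le0$ at every point of $\partial\Omega\cap B_R(Z)$. Then
\[
w(X)\le C\,(|X-Z|/R)^\alpha,
\]
where $C$ and $\alpha$ depend only on $d,\lambda,\Lambda,L$.
\end{Lemma}

\begin{proof}
Compare $w$ with $CR^{-\alpha}\Psi(\cdot-Z)$.
\end{proof}

Letting $R\to\infty$ gives the comparison principle for bounded subsolutions and supersolutions in $\Omega$. Perron's method, with barriers built from $\Psi$, gives the existence of $u_g$. Lemma \ref{bdry} also shows that if $g\ge\tilde g$ on $\partial\Omega\cap B_R(Z)$, then
\begin{equation}\label{locality}
u_g(X)\ge u_{\tilde g}(X)-C\|g-\tilde g\|_\infty\,(|X-Z|/R)^\alpha .
\end{equation}
The boundary modulus of continuity of $u_g$ is thus uniform over the operators satisfying A\ref{A1}. By uniqueness, $u_g$ depends continuously on $F$, locally uniformly in $\overline\Omega$. All this holds in bounded Lipschitz domains as well, with $R$ small.

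Now let $\Omega=H$, and let $g$ have period $\ell$. The interior H\"older estimate gives $\osc u_g(\cdot,t)\le C(\ell/t)^{\alpha'}\osc g$ for a universal $\alpha'>0$. By comparison, the maximum of $u_g(\cdot,t)$ is nonincreasing in $t$ and its minimum is nondecreasing. Hence $\T(g)$ exists, and
\begin{equation}\label{tail}
|u_g(x,t)-\T(g)|\le C(\ell/t)^{\alpha'}\osc g .
\end{equation}

The next lemma passes information from $F^*$ to $F$. It uses the compactness argument along the family $F_\mu$ that was applied to interior regularity in \cite{ST,PT}.

\begin{Lemma}\label{recession}
If $F^*$ exists, then $\beta^\pm(F)\ge\beta^\pm(F^*)$.
\end{Lemma}

\begin{proof}
Fix a periodic $g$. By stability and \eqref{tail}, its tail for $F_\mu$ converges to its tail for $F^*$. If $F_\mu(D^2v)=0$, then $v(\cdot/\sqrt\mu)$ solves \eqref{eq}. This function has the same range, boundary mean and tail as $v$, and its period tends to zero with $\mu$.
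\end{proof}

\section{Amplifying a defect}\label{amplify}

In this section $\Omega=H$. Let $\mathcal K$ be the closure of
\[
\{(g,u_g):g\in C(\R^n;[0,1])\}
\]
under weak-$*$ convergence in $L^\infty(\R^n)$ of the first entry and locally uniform convergence in $H$ of the second. This is a compact metrizable space. For $c\in[0,1]$ define
\[
m(c):=\min\{\|g\|_\infty:(g,u)\in\mathcal K,\ u\ge c\}.
\]
Constant data show that $0\le m(c)\le c$. Our aim is to prove that $m(1)=0$.

\begin{Lemma}[Substitution]\label{subst}
Let $\varphi$ be continuous and nondecreasing on $[0,1]$, with $m\le\varphi$. For every $g\in C(\R^n;[0,1])$ there is $(\bar g,u)\in\mathcal K$ such that $\bar g\le\varphi\circ g$ and $u\ge u_g$.
\end{Lemma}

\begin{proof}
Fix $\varepsilon>0$. Cover $\R^n$ by a locally finite family of closed cubes $Q_i$ with disjoint interiors, on each of which $\osc g\le\varepsilon$. Put $c_i=\min_{Q_i}g$. Choose continuous cutoffs $0\le\chi_i\le1$ with locally finite supports, such that $\chi_i=1$ near $Q_i$ and $\sum_i|\operatorname{supp}\chi_i\setminus Q_i|\le\varepsilon$.

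For each $i$ there are $g^i_j\in C(\R^n;[0,1])$ whose weak-$*$ limit as $j\to\infty$ is at most $\varphi(c_i)$, and whose solutions converge to a function that is at least $c_i$. Set
\[
g_j:=\max_i\chi_i\,g^i_j ,
\]
and let $(\bar g,u)\in\mathcal K$ be a subsequential limit of $(g_j,u_{g_j})$. Outside a fixed set of measure at most $\varepsilon$ we have $g_j=g_j^i$ on $Q_i$, and therefore $\bar g\le\varphi\circ g$.

Let $x\in Q_i$. Then $g_j\ge g^i_j$ in a ball $B_R'(x)$ that does not depend on $j$. By \eqref{locality},
\[
u(X)\ge c_i-C(|X-(x,0)|/R)^\alpha .
\]
So the lower limit of $u$ at $(x,0)$ is at least $g(x)-\varepsilon$, and comparison gives $u\ge u_g-\varepsilon$. Let $\varepsilon\to0$ and use the compactness of $\mathcal K$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{amp}]
Since $\beta^+(F)>0$, there are $w_j\in C(\R^n;[0,1])$, with periods tending to zero, such that $\T(w_j)\to e$ and $\langle w_j\rangle\to e-\beta$ for some $\beta>0$.

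Suppose that $m(c_0)>0$ for some $c_0<1$. For $\varepsilon$ small and $k\ge2$ large,
\[
S:=\sup_{c\in[0,1]}\big(m(c)-\varepsilon c-c^k\big)>0 .
\]
Put $\varphi(c)=S+\varepsilon c+c^k$. Then $m\le\varphi$ and $\sup(m-\varphi)=0$. Since $m(c)\le c$, there is $\kappa>0$ such that $m-\varphi\le-S/2$ outside $[\kappa,1-\kappa]$.

Let $c\in[\kappa,1-\kappa]$ and $0<a\le\kappa$. The functions
\[
g_j:=c+a\big(w_j(\cdot/\sqrt a)-e\big)
\]
take values in $[0,1]$, and $u_{g_j}\to c$ by \eqref{scaling} and \eqref{tail}. By Taylor's formula and $\varphi'\ge\varepsilon$, every weak-$*$ limit of $\varphi\circ g_j$ is at most $\varphi(c)-a\varepsilon\beta+k^2a^2$. Apply Lemma \ref{subst} to each $g_j$ and pass to a limit in $\mathcal K$. We get
\[
m(c)\le\varphi(c)-a\varepsilon\beta+k^2a^2\qquad\text{for all }c\in[\kappa,1-\kappa].
\]
For small $a$ this contradicts $\sup(m-\varphi)=0$.

Hence $m=0$ on $[0,1)$. Letting $c\to1$, we find that the pair of constants $(0,1)$ belongs to $\mathcal K$. For nonnegative functions, weak-$*$ convergence to zero implies convergence in $L^1_{\rm loc}$.
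\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofmain}

We first extend property (P) to solutions that have no boundary values.

\begin{Lemma}\label{stop}
Assume that $(F,\Omega)$ has property {\rm(P)}. There are $N>2$ and $\gamma\in(0,1/4)$, depending only on $d,\lambda,\Lambda,L,\delta$, for which the following holds. Let $E\subset\R^n$ be measurable and $a,h>0$. Let $u\ge0$ solve \eqref{eq} in $\bigcup_{x\in E}\Gamma_N^h(x)$, and suppose that its upper limit within $\Gamma_1(x)$ exceeds $a$ at every $x\in E$. If
\[
r\le\gamma\min\{h,\sqrt a\}\qquad\text{and}\qquad|B_r'(x_0)\setminus E|\le\gamma|B'_r|,
\]
then $u[x_0,r]\ge\gamma a$.
\end{Lemma}

\begin{proof}
Fix $\kappa\in(0,1/3)$ with $(1-3\kappa)^n\ge1-\delta/2$. We shall choose $N$, then a constant $C_1$, and finally $\gamma$.

By Vitali's covering theorem there are finitely many disjoint balls $B'_{R_i}(x_i)\subset B'_r(x_0)$ with $x_i\in E$, of total measure at least $(1-2\gamma)|B_r'|$, and points $[z_i,R_i]\in\Gamma_1(x_i)$ at which $u>a$. Set
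\[
\psi(y):=\frac2N\min_i\max\{|y-x_i|,R_i\},\qquad D:=\{[y,t]:t>\psi(y)\}.
\]
Then $D$ is a graph domain with constant $L+1$. Every point of $\overline D$ has positive height and lies in the closure of some $\Gamma_{N/2}(x_i)$. In particular, $u$ is defined and nonnegative in $\overline D\cap\{t<h\}$.

Put $b=a/C_1$. Choose $g\in C(\R^n;[0,b])$ equal to $b$ on the balls $B'_{(1-3\kappa)R_i}(x_i)$ and to $0$ outside the balls $B'_{(1-2\kappa)R_i}(x_i)$. We claim that
\begin{equation}\label{onD}
u_g-u\le\delta b/4\qquad\text{on }\partial D\cap\{t<h\}.
\end{equation}

Suppose first that $|y-x_i|>(1-\kappa)R_i$ for all $i$. Then
\[
\dist(y,\operatorname{supp}g)\ge\kappa\min_i\max\{|y-x_i|,R_i\}=\kappa N\psi(y)/2 .
\]
Lemma \ref{bdry} gives $u_g[y,\psi(y)]\le Cb(\kappa N)^{-\alpha}$. We fix $N$ so that this is at most $\delta b/4$.

Suppose next that $|y-x_i|\le(1-\kappa)R_i$ for some $i$. The balls are disjoint, so $|y-x_j|\ge\kappa R_i$ for $j\ne i$. Hence $2\kappa R_i/N\le\psi(y)\le R_i$. Join $[y,\psi(y)]$ to $[y,R_i]$ vertically, and continue to $[z_i,R_i]$ at constant height. This path has length at most $CR_i$ and stays in the closures of the cones $\Gamma_{N/2}(x_j)$. Thus $u\ge0$ in a neighborhood of the path of width $c(\kappa,N,L)R_i$. The Harnack inequality gives $u[y,\psi(y)]\ge a/C_1$, and this fixes $C_1$. Since $u_g\le b$, \eqref{onD} follows.

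We have $u_g-u\le b$ in $D\cap\{t<h\}$, and $\psi(x_0)<r$. Apply Lemma \ref{bdry} in $D$, at the point $[x_0,\psi(x_0)]$ and with radius $c(L)h$. We obtain
\[
(u_g-u)[x_0,r]\le\delta b/4+Cb(r/h)^\alpha .
\]
For $\gamma$ small, the right side is at most $\delta b/2$, and $g$ satisfies both conditions in Definition \ref{defP}. Therefore $u[x_0,r]\ge\delta b/2\ge\gamma a$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
Let $\underline u_N(x)$ and $\overline u_N(x)$ be the lower and upper limits of $u$ within $\Gamma_N(x)$, for $N\ge1$. For rational $c$ and $h$, let $E_{c,h}$ be the set of $x$ such that $u$ is defined and at least $c$ in $\Gamma_1^h(x)$. If $x$ is a density point of $E_{c,h}$, the part of $\Gamma_N(x)$ near its vertex is covered by the cones $\Gamma_1^h(y)$ with $y\in E_{c,h}$. Hence, for almost every $x$, the value $\underline u_N(x)=:\underline u(x)$ does not depend on $N$. The same holds for $\overline u_N=:\overline u$. From now on $N$ and $\gamma$ are as in Lemma \ref{stop}.

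Suppose that, for some $a>0$, $\underline u$ is finite and $\overline u>\underline u+a$ on a set of positive measure. Given $\varepsilon>0$, we find $c$, $h$ and a subset $E$ of positive measure such that
\[
c<\underline u(x)<c+\varepsilon\qquad\text{and}\qquad u\ge c\ \text{ in }\Gamma_N^h(x)\qquad\text{for all }x\in E .
\]
Let $x_0\in E$ be a density point. Lemma \ref{stop} gives $u[x_0,r]-c\ge\gamma a$ for all small $r$. By the Harnack inequality, $\underline u(x_0)\ge c+\gamma a/C$, where $C$ does not depend on $\varepsilon$. This is a contradiction for small $\varepsilon$.

Suppose finally that $\underline u=+\infty$ on a set of positive measure. Choose $h$ and a subset $E$ of positive measure with $u\ge0$ in $\Gamma_N^h(x)$ for $x\in E$. Fix a density point $x_0\in E$ and one sufficiently small $r$. Lemma \ref{stop} gives $u[x_0,r]\ge\gamma a$ for every $a\ge1$, which is impossible.
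\end{proof}

\begin{Lemma}\label{PfromBeta}
If $\beta^-(F)=0$, then $(F,H)$ has property {\rm(P)}.
\end{Lemma}

\begin{proof}
By \eqref{scaling} and a translation, we may take $b=1$ and $x_0=0$. Let $g$ and $r$ be as in Definition \ref{defP}, and put $\ell=r/K^2$ for a large $K$. Let $0\le\chi\le1$ be a continuous cutoff supported in $B'_r$ and equal to $1$ on $B'_{r/2}$. Set
\[
\tilde g:=\Big(1-\sum_{z\in\mathbb Z^n}\big(\chi(1-g)\big)(\cdot+\ell z)\Big)^+ .
\]
This function has period $\ell$, satisfies $\tilde g\le g$ on $B'_{r/2}$, and has mean at least $1-C\delta K^{2n}$. Since $\beta^-(F)=0$ and $\ell\le\sqrt\delta$, we have $\T(\tilde g)\ge1/2$ once $\delta$ is small in terms of $K$ and $F$. By \eqref{tail} and \eqref{locality},
\[
u_g(0,r/K)\ge\tfrac12-CK^{-\alpha'}-CK^{-\alpha}.
\]
Fix $K$ so that the right side is at least $1/4$. The Harnack inequality gives $u_g(0,r)\ge c(K)$. It remains to take $\delta\le c(K)$.
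\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The first assertion follows from Lemma \ref{PfromBeta} and Proposition \ref{local}, applied to $F$ or to $\widetilde F$.

For the second, let $\mathcal U$ be the compact metrizable space of solutions $0\le u\le1$ in $H$. The solutions $u_g$ are dense in $\mathcal U$, because $u(x,t+\tau)\to u(x,t)$ as $\tau\to0$. Consider the open sets
\[
\mathcal O_k:=\Big\{u\in\mathcal U:\int_{B'_k}u(x,t)\,dx<2^{-k}\ \text{ for some }t\in(0,1/k)\Big\}.
\]

Fix $g\in C(\R^n;[0,1])$. With $v_j$ from Proposition \ref{amp}, set
\[
g_j:=(g+v_j-1)^+\le\min\{g,v_j\}.
\]
Let $u$ be a subsequential limit of $u_{g_j}$, so that $u\le u_g$. Given $x$ and $\varepsilon>0$, we have $g_j\ge g(x)-\varepsilon-1+v_j$ in a fixed ball around $x$. Since $u_{v_j}\to1$, \eqref{locality} shows that the lower limit of $u$ at $(x,0)$ is at least $g(x)-\varepsilon$. By comparison, $u=u_g$.

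Thus $u_{g_j}\to u_g$, while $g_j\to0$ in $L^1_{\rm loc}$. Hence each $\mathcal O_k$ is dense. If $u\in\bigcap_k\mathcal O_k$, there are $t_k\to0$ with $\sum_ku(x,t_k)<\infty$ for almost every $x$, and so $\liminf_{t\to0}u(x,t)=0$ almost everywhere. The same argument for $\widetilde F$ gives a residual set on which the upper limit is $1$ almost everywhere. Baire's theorem completes the proof.
\end{proof}

\section{The Fatou theorem in Lipschitz domains}\label{dini}

We now give an explicit sufficient condition. It is one-sided and involves no convexity.

\begin{Assumption}\label{A2}
There are a positive definite matrix $A$ and a nonincreasing function $\omega:[0,\infty)\to[0,\infty)$ such that
\[
F(M)=0\ \Longrightarrow\ \tr(AM)\le\omega(|M|)\,|M|,\qquad\text{and}\qquad\int_1^\infty\omega(s)^2\,\frac{ds}s<\infty .
\]
\end{Assumption}

\begin{Theorem}\label{thdini}
Assume A\ref{A1} and A\ref{A2}. In a Lipschitz domain, every solution of \eqref{eq} that is bounded below has a finite nontangential limit at almost every boundary point. If $\widetilde F$ satisfies A\ref{A2} instead, the same holds for solutions bounded above.
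\end{Theorem}

\begin{proof}
The assumptions are preserved by rotations, and Proposition \ref{local} is local. It is therefore enough to prove (P) in a graph domain $\Omega$. Our constants will depend on $\Omega$ only through $L$, so by \eqref{scaling} we may take $b=1$. Write $\rho(X)=\dist(X,\partial\Omega)$.

\smallskip
\noindent\textbf{Step 1} (A lower bound for $F$). Note that $\omega(\tau)\tau\le\omega(\sigma)\tau+\omega(0)\sigma$ for all $\tau,\sigma\ge0$. Given $M$, choose $s$ with $F(M+sI)=0$. Then $F(M)\ge-d\Lambda s^+$, and
\[
\tr(AM)+s\tr A\le\omega(\sigma)\big(|M|+\sqrt d\,|s|\big)+\omega(0)\sigma .
\]
Since $\omega(\sigma)\to0$, there is $\sigma_0\ge1$ such that
\begin{equation}\label{Flower}
F(M)\ge-C\big(\omega(\sigma)|M|+\omega(0)\sigma-\tr(AM)\big)^+\qquad\text{for all }\sigma\ge\sigma_0 .
\end{equation}

\noindent\textbf{Step 2} (An approximate subsolution). Let $g\in C(\R^n;[0,1])$, and let $h$ be the bounded solution of $\tr(AD^2h)=0$ in $\Omega$ with boundary values $g$. Interior estimates give $\rho^k|D^kh|\le C$ for $k\le3$, and $\rho|\nabla h|\to0$ at every boundary point. Let $\tilde\rho$ be a regularized distance \cite[Chapter VI]{St}: it is smooth, comparable to $\rho$, and satisfies $|\nabla\tilde\rho|+\rho|D^2\tilde\rho|\le C$. In the manner of Bernstein's method, set
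\[
W:=h^2+\kappa\tilde\rho^2|\nabla h|^2,\qquad J^2:=|\nabla h|^2+\rho^2|D^2h|^2 .
\]
For a small $\kappa>0$,
\[
\tr(AD^2W)\ge c|\nabla h|^2+\kappa\big(c\rho^2|D^2h|^2-C\rho|\nabla h||D^2h|-C|\nabla h|^2\big)\ge c'J^2 .
\]
Every term of $D^2W$ contains a factor $\nabla h$ or $D^2h$. Estimating the other factors by the interior bounds, we get $|D^2W|\le CJ/\rho$. Now use \eqref{Flower} with $\sigma=1/\rho$, together with Young's inequality. In $\{\rho<1/\sigma_0\}$ we obtain
\begin{equation}\label{FW}
F(D^2W)\ge-\frac{\eta(\rho)}{\rho^2},\qquad\eta(s):=C\big(\omega(1/s)^2+s\big).
\end{equation}
The function $\eta$ is nondecreasing, and $\int_0^1\eta(s)\,ds/s<\infty$. Also, $W$ is bounded and has boundary values $g^2\le g$.

\smallskip
\noindent\textbf{Step 3} (Removing the error). Put $\zeta(X):=\inf_{Z\in\partial\Omega}\Psi(X-Z)$. Then $\zeta$ is comparable to $\rho^\alpha$, and the infimum is attained at a point $Z$ with $|X-Z|\le C\rho(X)$. By \eqref{miller}, $\PP^+(D^2\zeta)\le-c_0\zeta/\rho^2$ for some $c_0>0$.

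Choose a positive, bounded, continuous, nondecreasing function $\tilde\eta$ on $(0,\infty)$, with $\int_0^1\tilde\eta(s)\,ds/s<\infty$ and $c_0\tilde\eta(\zeta)\ge\eta(\rho)$ in $\{\rho<1/\sigma_0\}$. Define
\[
\Theta(\tau):=\int_0^\infty\min\{s,\tau\}\,\tilde\eta(s)\,\frac{ds}{s^2}.
\]
Then $\Theta$ is $C^2$, increasing and concave on $(0,\infty)$, with $\Theta(0+)=0$ and $\tau\Theta'(\tau)\ge\tilde\eta(\tau)$. Hence
\[
\PP^+\big(D^2\Theta(\zeta)\big)\le-\eta(\rho)/\rho^2\qquad\text{in }\{\rho<1/\sigma_0\}.
\]
By \eqref{FW} and A\ref{A1}, $W-\Theta(\zeta)$ is a subsolution of \eqref{eq} in this region. Apply Lemma \ref{bdry} to $W-\Theta(\zeta)-u_g$, with $R=1/\sigma_0$. It gives
\begin{equation}\label{ugh}
u_g\ge h^2-\Theta(C\rho^\alpha)-C\rho^\alpha\qquad\text{in }\{\rho<1/\sigma_0\},
\end{equation}
with constants independent of $g$.

\smallskip
\noindent\textbf{Step 4} (Conclusion). Let $g$ and $r$ be as in Definition \ref{defP}, with $\delta\le1/4$. Then $g\ge1/2$ on at least half of $B'_r(x_0)$. By Dahlberg's theorem \cite{D1}, harmonic measure and surface measure on a Lipschitz graph are mutually absolutely continuous, uniformly over all scales and locations. After a linear change of variables, this gives $h[x_0,r]\ge c_1(d,L,A)>0$. Since $\rho[x_0,r]\le r\le\sqrt\delta$, \eqref{ugh} yields $u_g[x_0,r]\ge c_1^2/2\ge\delta$ for small $\delta$.
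\end{proof}

\section{Optimality of the square-Dini condition}\label{sharp}

The integral condition in A\ref{A2} cannot be weakened, even for a two-sided bound around the laplacian. As in the linear counterexamples of \cite{CFK,FJK}, the construction accumulates small contributions from many lacunary scales.

\begin{Theorem}\label{thsharp}
Let $\omega:[0,\infty)\to(0,\infty)$ be nonincreasing and tend to zero, with $\int_1^\infty\omega(s)^2\,ds/s=\infty$. There is a rotation invariant operator $F$ satisfying A\ref{A1} and
\[
|F(M)-\tr M|\le\omega(|M|)\,|M|
\]
for which $\beta^+(F)>0$ and $\beta^-(F)>0$.
\end{Theorem}

\begin{proof}
We may assume that $\omega\le1/6$. Put $\psi(s)=\int_s^{2s}\omega$, so that $s\omega(2s)\le\psi(s)\le s\omega(s)$. We take
\[
F(M):=\tr M+\chi(\log|M|)\,\psi(|M|),
\]
where the $1$-Lipschitz function $\chi:\R\to[-1,1]$ is chosen in Step 3. The function $s\mapsto\chi(\log s)\psi(s)$ has Lipschitz constant at most $1/2$. Hence A\ref{A1} holds with $\lambda=1/2$ and $\Lambda=3/2$.

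\smallskip
\noindent\textbf{Step 1} (A periodic profile). Set $N_k=10^k$, $\omega_k=\omega(N_k^2)$ and $a_k=\kappa\omega_k$, where $\kappa\in(0,1)$ is a small absolute constant. Then $\sum\omega_k^2=\infty$. For integers $p\le p'$, with $p$ large, put
\[
h:=\sum_{k=p}^{p'}a_ke^{-N_kt}\cos(N_kx_1),\qquad G(t):=\sum_{k=p}^{p'}a_kN_ke^{-N_kt},\qquad S:=\sum_{k=p}^{p'}\omega_k^2 .
\]
The function $h$ is harmonic, $|\nabla h|\le G$, and $\int_0^\infty tG^2\,dt\le C\kappa^2S$.

Call $k$ \emph{good} if $2^ja_j\le2^ka_k$ for $p\le j\le k$. For every $k$ there is a good $j\le k$ with $a_k\le2^{j-k}a_j$. Hence $\sum_{k\text{ good}}\omega_k^2\ge3S/4$. If $k$ is good and $1\le N_kt\le2$, the $k$-th term dominates $D^2h$, because
\[
e^{-2}-\sum_{i\ge1}50^{-i}-\sum_{i\ge1}100^ie^{-10^i}>\frac1{10}.
\]
On such a \emph{good layer} we therefore have
\begin{equation}\label{layer}
\tfrac1{10}a_kN_k^2\le|D^2h|\le a_kN_k^2,\qquad G\le Ca_kN_k .
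\end{equation}

Fix a smooth nonzero function $0\le\theta\le1$ supported in $[1,2]$. Define
\[
q(t):=\frac1{20}\sum_{k\text{ good}}\omega_ka_kN_k^2\,\theta(N_kt),\qquad y(t):=\int_t^\infty(s-t)\big(q(s)-4G(s)^2\big)\,ds .
\]
Summing geometric series gives $\int_t^\infty(q+4G^2)\le C\omega_pG(t)$. So $|y'|\le G$ for large $p$. Moreover $y(0)\ge(c\kappa-C\kappa^2)S$, and we fix $\kappa$ so that $y(0)\ge c'S$ with $c'>0$.

Let $\Phi(s)=1/(1+e^{-s})$, which satisfies $|\Phi''|\le\Phi'\le1/4$. Set
\[
v:=\Phi(h-y),\qquad g:=v(\cdot,0).
\]
Then $0\le g\le1$, $g$ has period $2\pi/N_p$, and $v\to1/2$ as $t\to\infty$. Since $\langle h(\cdot,0)^2\rangle\le S$ and $y(0)\ge c'S$, Chebyshev's inequality shows that $\langle g\rangle\le1/4$ when $S$ is large. We fix $p'=p'(p)$ accordingly.

\smallskip
\noindent\textbf{Step 2} (The differential inequality). We claim that
\begin{equation}\label{subsol}
\Delta v+\psi(|D^2v|)\ge0\qquad\text{in }H .
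\end{equation}
Below, $\Phi'$ is evaluated at $h-y$. Since $|\nabla(h-y)|\le2G$ and $y''=q-4G^2$, we have
\[
\Delta v\ge-\Phi'q,\qquad|D^2v-\Phi'D^2h|\le\Phi'\,(q+8G^2).
\]
Outside the good layers $q=0$, and \eqref{subsol} holds. On a good layer $q+8G^2\le C\omega_ka_kN_k^2$. For large $p$, \eqref{layer} then gives
\[
\tfrac1{20}\Phi'a_kN_k^2\le|D^2v|\le N_k^2/2 .
\]
Consequently $\psi(|D^2v|)\ge\omega_k|D^2v|\ge\Phi'q$, which proves \eqref{subsol}.

\smallskip
\noindent\textbf{Step 3} (Choice of $\chi$). Let $K_p=\max\{N_p,\sup_H|D^2v|\}$, which is finite and does not depend on $\chi$. Suppose that $\chi=1$ on $I_p:=[\log N_p,\log K_p]$. For $t\ge1/N_p$ we have $|D^2v|\le CN_p^2e^{-N_pt}$. So \eqref{subsol} gives, for all $t>0$,
\[
F(D^2v)\ge-\min\{N_p,|D^2v|\}\ge-CN_p^{3/2}e^{-N_pt/2}.
\]
Hence $v+C'N_p^{-1/2}e^{-N_pt/2}$ is a bounded subsolution of \eqref{eq}. By comparison, $\T(g)\ge1/2-C'N_p^{-1/2}$. Thus $\T(g)-\langle g\rangle\ge1/8$ for large $p$. If instead $\chi=-1$ on $I_p$, the same conclusion holds for $\widetilde F$.

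Choose $p_i\to\infty$ such that consecutive intervals $I_{p_i}$ are at distance at least $2$. Let $\chi=(-1)^i$ on $I_{p_i}$, and interpolate linearly. Then $\beta^\pm(F)\ge1/8$.
\end{proof}

\section{Operators that are odd at infinity}\label{odd}

Our last result is a counterpart of Wolff's theorem for all equations that are odd and nonlinear at infinity.

\begin{Theorem}\label{thodd}
Assume A\ref{A1}. Suppose that $F^*$ exists, that $F^*(-M)=-F^*(M)$, and that $\{F^*=0\}$ is not a hyperplane. Then, in every half-space and every bounded Lipschitz domain, \eqref{eq} has a bounded solution with a nontangential limit at almost no boundary point.
\end{Theorem}

Together with Theorem \ref{thdini}, this shows that an odd homogeneous equation satisfies the Fatou theorem in such a domain if and only if it is equivalent to a linear equation. The main step is a rigidity statement, which does not use oddness.

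\begin{Proposition}\label{rigid}
Let $F$ satisfy A\ref{A1} and be positively homogeneous of degree one. If $\beta^+(F)=\beta^-(F)=0$, then $\Sigma:=\{F=0\}$ is a hyperplane.
\end{Proposition}

Call an operator \emph{conservative} if its solutions in $H$ satisfy $\langle u_g(\cdot,t)\rangle=\langle g\rangle$ for all continuous periodic $g$ and all $t>0$. For $F$ as in Proposition \ref{rigid}, set
\[
\mathcal M:=\{M\in\Sigma:\ F(M+\cdot)\text{ is conservative}\}.
\]
This set is closed, by stability. By homogeneity, the vanishing of both defects means that $\T(g)=\langle g\rangle$ for every periodic $g$. Since $u_g(\cdot,t)$ and $g$ have the same tail, $0\in\mathcal M$.

The next lemma shows that $\mathcal M$ propagates along solutions. It rests on the observation of Crandall and Tartar \cite{CT} that order and mass preservation give $L^1$ bounds. Such bounds survive a blow-up.

\begin{Lemma}\label{propagate}
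Let $M\in\mathcal M$, and let $u$ be a bounded periodic solution of $F(M+D^2u)=0$ in $H$. If $u$ is $C^2$ near $X_0$, then $M':=M+D^2u(X_0)$ belongs to $\mathcal M$.
\end{Lemma}

\begin{proof}
Translate $X_0$ to the origin and restrict $u$ to the new upper half-space. Let $\phi\ge0$ be continuous and periodic, and let $w$ be the bounded solution of $F(M'+D^2w)=0$ with datum $\phi$. Let $Q_R=[-R,R]^n$. Choose a continuous $\phi_R$ with $0\le\phi_R\le\phi$, equal to $\phi$ on $Q_R$ and supported in $Q_{R+1}$.

For small $\varepsilon$, extend $\varepsilon^2\phi_R(\cdot/\varepsilon)$ with the period of $u$, and add it to $u(\cdot,0)$. Let $u^\varepsilon$ be the solution for $F(M+\cdot)$ with this datum. Set
\[
z_\varepsilon(X):=\varepsilon^{-2}(u^\varepsilon-u)(\varepsilon X).
\]
Then $0\le z_\varepsilon\le\sup\phi$, and $z_\varepsilon$ is in the Pucci class. Since $M\in\mathcal M$, the integral of $z_\varepsilon(\cdot,t)$ over a period cell equals $\int\phi_R$.

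Along a subsequence, $z_\varepsilon\to z$ locally uniformly in $\overline H$, with $z(\cdot,0)=\phi_R$. Taylor's formula for $u$ and stability give $F(M'+D^2z)=0$. By Fatou's lemma,
\[
\int_{\R^n}z(x,t)\,dx\le\int_{\R^n}\phi_R .
\]
By \eqref{locality}, $z(x,t)\ge w(x,t)-C(t/\dist(x,\partial Q_R))^\alpha$ for $x$ inside $Q_R$. Divide by $|Q_R|$ and let $R\to\infty$. We get $\langle w(\cdot,t)\rangle\le\langle\phi\rangle$.

For $\phi\le0$, the same argument gives the reverse inequality. Adding a constant to $\phi$ does not change the difference of the two sides. So equality holds for every periodic $\phi$.
\end{proof}

By ellipticity, $\Sigma$ is a graph over $V:=\{M\in\mathcal S(d):M_{dd}=0\}$. That is,
\[
\Sigma=\{P+\Xi(P)\,e_d\otimes e_d:\ P\in V\},
\]
where $\Xi$ is Lipschitz and positively homogeneous of degree one. Let $\mathcal V\subset V$ be the closed set that corresponds to $\mathcal M$. For $\xi=e_i$ or $\xi=e_i+e_j$, with $i,j\le n$ and $i\ne j$, identify $\R^2$ with the plane
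\[
V_\xi:=\{Y_1\,\xi\otimes\xi+Y_2\,(\xi\otimes e_d+e_d\otimes\xi):\ Y\in\R^2\}.
\]
These planes span $V$.

\begin{Lemma}\label{meanvalue}
There are $c,C>0$ with the following property. For every $P\in\mathcal V$, every $\xi$ as above and every $\varepsilon>0$, there is a probability measure $\nu$ on $V_\xi$, supported in $\{Y:|Y|\le C\varepsilon,\ P+Y\in\mathcal V\}$, such that
\[
\int Y\,d\nu=0,\qquad\int Y\otimes Y\,d\nu\ge c\varepsilon^2I,\qquad\int\Xi(P+Y)\,d\nu=\Xi(P).
\]
\end{Lemma}

\begin{proof}
Let $M\in\mathcal M$ correspond to $P$. By uniqueness, the solution for $F(M+\cdot)$ with datum $\varepsilon\cos(\xi\cdot x)$ has the form $\varepsilon w(s,t)$, where $s=\xi\cdot x$. The function $w$ solves a translation invariant equation in two variables, with ellipticity constants independent of $M$ and $\varepsilon$. By Nirenberg's theorem \cite{Nir} (see \cite[Chapter 4]{FR} for viscosity solutions), such solutions have interior $C^{2,\bar\alpha}$ estimates that depend only on ellipticity.

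Put $Y=\varepsilon(w_{ss},w_{st})$. The equation reads
\[
\varepsilon w_{tt}=\Xi(P+Y)-\Xi(P),
\]
and $P+Y\in\mathcal V$ by Lemma \ref{propagate}. For each $t$, the mean of $Y$ over $s\in[0,2\pi]$ is zero by periodicity. The mean of $w_{tt}$ is zero because $M\in\mathcal M$.

Let $\nu$ be the law of $Y$ under the uniform measure on $[0,2\pi]\times[1/k,k]$. It remains to find $k\ge2$, independent of $M$ and $\varepsilon$, such that
\[
\int_{1/k}^k\int_0^{2\pi}(\theta\cdot\nabla w_s)^2\,ds\,dt\ge\frac1k\qquad\text{for all unit vectors }\theta\in\R^2.
\]
Suppose that there is no such $k$. Compactness then gives a unit vector $\theta$ and a $C^2$ function $w$ on $\{t>0\}$, periodic in $s$, with boundary values $\cos s$, such that $|\nabla w|\le C/t$ and $\theta\cdot\nabla w_s\equiv0$. If $\theta_2=0$, periodicity gives $w_s\equiv0$. If $\theta_2\ne0$, then $w_s$ is constant on lines along which $t\to\infty$, and again $w_s\equiv0$. This contradicts the boundary values.
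\end{proof}

\begin{proof}[Proof of Proposition \ref{rigid}]
Let $\PP_0^\pm$ be the planar Pucci operators with constants $c$ and $C^2$, taken from Lemma \ref{meanvalue}. Fix $P\in\mathcal V$ and $\xi$, and let $K=\{Y\in V_\xi:P+Y\in\mathcal V\}$. This set is closed and nonempty.

Suppose that a $C^2$ function $\phi$ has a local maximum relative to $K$ at $Y_0$. Apply Lemma \ref{meanvalue} at $P+Y_0$, expand $\phi$ to second order, and let $\varepsilon\to0$. We find $\PP_0^-(D^2\phi(Y_0))\le0$. If there were a point $Y_1\notin K$, the function $|Y-Y_1|^{-p}$ with $p$ large would violate this inequality at a point of $K$ nearest to $Y_1$. Hence $K=V_\xi$.

Since $0\in\mathcal V$ and the planes $V_\xi$ span $V$, we conclude that $\mathcal V=V$. The same expansion, combined with the last identity in Lemma \ref{meanvalue}, now shows that $Y\mapsto\Xi(P+Y)$ is in the Pucci class of $\PP_0^\pm$ on $V_\xi$, for every $P\in V$.

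Take $P=0$, and write $\Xi|_{V_\xi}=r\,k(\vartheta)$ in polar coordinates. A test function $r\phi(\vartheta)$ has hessian $r^{-1}(\phi''+\phi)\,e_\vartheta\otimes e_\vartheta$. Hence $k''+k=0$ in the viscosity sense, and $\Xi$ is linear on $V_\xi$.

For general $P$, the function $\Xi(P+Y)-\Xi(Y)$ is then in the Pucci class on $V_\xi$. It is bounded because $\Xi$ is Lipschitz, so it is constant by the Harnack inequality. Thus $\Xi(P+Y)=\Xi(P)+\Xi(Y)$ for all $P\in V$ and $Y\in V_\xi$. It follows that $\Xi$ is linear on $V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thodd}]
Since $F^*$ is its own dual, $\beta^+(F^*)=\beta^-(F^*)$. By Proposition \ref{rigid}, both are positive. This remains true after any rotation of coordinates. Lemma \ref{recession} and Theorem \ref{main} settle the case of half-spaces.

Let $\Omega$ be a bounded Lipschitz domain with surface measure $\sigma$. Fix $g\in C(\partial\Omega;[0,1])$ and a small $\varepsilon>0$. We shall construct $g'\in C(\partial\Omega;[0,1])$ such that
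\begin{equation}\label{dense}
\int_{\partial\Omega}g'\,d\sigma\le C\varepsilon,\qquad|u_{g'}-u_g|\le\varepsilon\quad\text{in }\{\dist(\cdot,\partial\Omega)\ge\varepsilon\}.
\end{equation}
The number $\tau>0$ below will be chosen in terms of $\varepsilon$.

\smallskip
\noindent\textbf{Step 1} (One patch). For almost every $Z\in\partial\Omega$, the domains $(\Omega-Z)/r$ converge to a half-space $H_Z$ as $r\to0$, and their surface measures converge weakly. We claim that, for such $Z$ and all small $r$, there is $v\in C(\partial\Omega;[0,1])$ equal to $1$ outside $B_{(1-2\varepsilon)r}(Z)$, with
\begin{equation}\label{patch}
\int_{B_r(Z)}v\,d\sigma\le C\varepsilon\,\sigma(B_r(Z)),\qquad u_v\ge1-\tau\quad\text{on }\overline\Omega\cap\partial B_{(1-\varepsilon)r}(Z).
\end{equation}

Take $v_j$ from Proposition \ref{amp}, for $F^*$ in $H_Z$, and extend it to $\R^d$ as a constant along normal lines. Let $0\le\chi\le1$ be continuous, equal to $1$ on $B_{1-3\varepsilon}$ and supported in $B_{1-2\varepsilon}$. Put $v^0=\max\{v_j,1-\chi\}$. For large $j$, the integral of $v^0$ over $B_1\cap\partial H_Z$ is at most $C\varepsilon$. Also for large $j$, the solution for $F^*$ with datum $v^0$ is at least $1-\tau/2$ on $\overline{H_Z}\cap\partial B_{1-\varepsilon}$. Near $\partial H_Z$ this follows from \eqref{locality}, and elsewhere from $v^0\ge v_j$.

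Fix such a $j$, and put $v(X)=v^0((X-Z)/r)$. The functions $u_v(Z+r\,\cdot)$ solve the equation of $F_{r^2}$, and they are equicontinuous up to the boundary by Lemma \ref{bdry}. As $r\to0$ they converge to the solution for $F^*$ with datum $v^0$. This proves \eqref{patch}.

\smallskip
\noindent\textbf{Step 2} (Many patches). By Vitali's theorem, choose finitely many disjoint balls $B^i=B_{r_i}(Z_i)$ as in Step 1, with functions $v^i$, that cover $\partial\Omega$ up to measure $\varepsilon$. We require that $r_i<\varepsilon$ and that $\osc u_g\le\tau$ on each $\overline{\Omega\cap B^i}$. Set
\[
g':=\Big(g-\sum_i(1-v^i)\Big)^+ .
\]
Then $g'\le g$, and $g'\le v^i$ in $B^i$. This gives the first estimate in \eqref{dense}.

Let $S$ be the maximum of $u_g-u_{g'}\ge0$ over $\overline\Omega\setminus\bigcup_iB_{(1-\varepsilon)r_i}(Z_i)$, and suppose that $S>0$. The two data agree outside these balls. So $S$ is attained at a point $X_0$ of one of the spheres $\partial B_{(1-\varepsilon)r_i}(Z_i)$. Consider
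\[
w:=g(Z_i)-\tau-1+u_{v^i}-u_{g'}\qquad\text{in }\Omega\cap B^i .
\]
We have $w\le0$ on $\partial\Omega\cap B^i$ and $w\le S$ on $\Omega\cap\partial B^i$. By \eqref{patch}, $w(X_0)\ge S-3\tau$.

Extend $w^+$ by zero to $B^i\setminus\Omega$. Then $S-w^+$ is a nonnegative supersolution for $\PP^-$ in $B^i$, and it equals $S$ on an exterior cone at $Z_i$. The weak Harnack inequality \cite[Theorem 4.8]{CC} gives $w(X_0)\le(1-c(\varepsilon))S$, where $c(\varepsilon)>0$ does not depend on $\tau$. Hence $S\le3\tau/c(\varepsilon)$. Choosing $\tau\le\varepsilon c(\varepsilon)/3$ proves \eqref{dense}.

\smallskip
\noindent\textbf{Step 3} (Conclusion). Let $\mathcal U$ be the closure of $\{u_g:g\in C(\partial\Omega;[0,1])\}$ under locally uniform convergence. Choose a continuous vector field $e$ on $\partial\Omega$ such that the segments $Z+te(Z)$, $0<t\le1$, lie in $\Omega$ and are nontangential. By \eqref{dense}, the open sets
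\[
\Big\{u\in\mathcal U:\int_{\partial\Omega}u(Z+te(Z))\,d\sigma<2^{-k}\ \text{ for some }t\in(0,1/k)\Big\}
\]
are dense in $\mathcal U$. The operator $\widetilde F$ has the same recession function as $F$, so the same holds with $1-u$ in place of $u$. By Baire's theorem, some $u\in\mathcal U$ belongs to all these sets. It has lower limit $0$ and upper limit $1$ along almost every segment.
\end{proof}

\end{document}
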